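# A compactness theorem for Palais–Smale sequences of the $p$-energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** *For $1<p<\infty$, let $M$ be a Riemannian $n$-manifold and $N$ a closed Riemannian manifold. Suppose that $\{u_k\}\subset W^{1,p}(M,N)$ has bounded $p$-energy, and that its first variations, in the target and in the domain, tend to zero. We prove that every weak limit of $\{u_k\}$ is weakly $p$-harmonic, and that a subsequence converges strongly unless $p\in\{2,\dots,n\}$. For these integers strong convergence fails. In particular, for non-integer $p$ the $p$-energy on a closed manifold of any dimension satisfies the Palais–Smale condition and the minimax principle, whatever the target.*

## §1 Introduction

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge2$ without boundary, for instance a closed manifold or a domain in $\mathbf R^n$. Let $N\subset\mathbf R^L$ be a smooth closed submanifold. For $1<p<\infty$, denote by $W^{1,p}(M,N)$ the set of maps $u\in W^{1,p}_{\rm loc}(M,\mathbf R^L)$ with values in $N$ and finite $p$-energy
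$$E_p(u)=\int_M|du|^p .$$
Let $\Pi$ be the nearest point projection onto $N$. For $y\in N$, let $P(y)=D\Pi(y)$ be the orthogonal projection onto $T_yN$.

A map can be varied in two ways. For a compactly supported $\varphi\in W^{1,p}\cap L^\infty(M,\mathbf R^L)$, the derivative of $E_p(\Pi(u+t\varphi))$ at $t=0$ is $p\,\tau(u)[\varphi]$, where
$$\tau(u)[\varphi]=\int_M|du|^{p-2}\langle du,d(P(u)\varphi)\rangle. \tag{1.1}$$
For a compactly supported $C^1$ vector field $X$ and $\Psi_t=\exp(tX)$, the derivative of $E_p(u\circ\Psi_t^{-1})$ at $t=0$ is
$$\sigma(u)[X]=\int_M\Big(|du|^p\operatorname{div}X-p|du|^{p-2}\sum_i\langle du(e_i),du(\nabla_{e_i}X)\rangle\Big), \tag{1.2}$$
where $\{e_i\}$ is an orthonormal frame. The map $u$ is *weakly $p$-harmonic* if $\tau(u)=0$, and *stationary $p$-harmonic* if also $\sigma(u)=0$.

For $p>n$ the energy satisfies the Palais–Smale condition [P], which is the starting point of Sacks–Uhlenbeck [SaU]. We are concerned with the remaining exponents.

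**Question A.** *Let $1<p\le n$, and let $\{u_k\}$ be critical or almost critical points of $E_p$ with bounded energy. Is every weak limit weakly $p$-harmonic? For which $p$ does a subsequence converge strongly?*

For exact solutions there are several answers. Minimizers are strongly compact (Hardt–Lin [HL], Luckhaus [L]). Weakly $p$-harmonic maps into homogeneous spaces are closed under weak convergence (Toro–Wang [TW]). For $p=2$, weak limits of stationary maps are weakly harmonic, and the loss of energy was analyzed by Lin [Li] on the basis of Bethuel's regularity theorem [B2].

Non-integer exponents are known to be special. For these, Naber–Valtorta–Veronelli [NVV] proved strong compactness of stationary maps into homogeneous targets, and Wang [W1] proved it for critical points of a Ginzburg–Landau relaxation of $E_p$. These two results, like [Li], depend on small-energy regularity, which almost critical points do not have.

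For almost critical points and general targets, the first part of Question A was answered in the conformal case $p=n$. This is due to Bethuel [B1] for $n=2$ (see also Freire–Müller–Struwe [FMS]), and to Wang [W2] for $n\ge3$. Strong convergence fails there because of bubbling.

We treat all exponents by taking both kinds of variation into account. Put
$$\|\varphi\|=\|\varphi\|_{L^\infty}+\|d\varphi\|_{L^p},\qquad \|X\|=\sup_M\,(|X|+|\nabla X|),$$
and let $\|\tau(u)\|$ and $\|\sigma(u)\|$ be the dual norms.

**Definition.** *A sequence $\{u_k\}\subset W^{1,p}(M,N)$ is a Palais–Smale sequence if*
$$\sup_kE_p(u_k)<\infty,\qquad \|\tau(u_k)\|\to0,\qquad \|\sigma(u_k)\|\to0. \tag{1.3}$$

The condition on $\tau$ is implied by the one used in [W2]. The condition on $\sigma$ costs nothing in variational problems, since minimax arguments produce sequences satisfying all of (1.3); see §5. Our main result is the following.

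**Theorem B.** *(a) If $p\notin\{2,\dots,n\}$, every Palais–Smale sequence has a subsequence converging strongly in $W^{1,p}_{\rm loc}$ to a stationary $p$-harmonic map.*

*(b) If $p\in\{2,\dots,n\}$, $\dim N\ge1$, and $M$ is a bounded domain in $\mathbf R^n$ or the torus $\mathbf R^n/\mathbf Z^n$, there is a Palais–Smale sequence with no such subsequence.*

Thus raising the exponent of the Dirichlet energy slightly above $2$ restores the Palais–Smale condition in every dimension, and not only on surfaces. At the exceptional exponents the equation still passes to the limit.

**Theorem C.** *For every $1<p<\infty$, every weak $W^{1,p}_{\rm loc}$ limit of a Palais–Smale sequence is weakly $p$-harmonic. If $p=n$, the condition on $\sigma$ in (1.3) is not needed.*

The last sentence is the theorem of [B1] and [W2], of which we obtain a short proof. For $p<n$ and general targets, Theorem C appears to be new even when $p=2$. Both theorems apply in particular to sequences of stationary $p$-harmonic maps.

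Theorem B makes it possible to do critical point theory directly on $W^{1,p}(M,N)$, with its strong topology.

**Theorem D.** *Let $M$ be closed, $p\notin\{2,\dots,n\}$ and $0<b\le\infty$. Let $Z$ be a compact metric space and $Z_0\subset Z$ a closed, possibly empty, subset. Let $\Gamma$ be a nonempty family of continuous maps $F:Z\to\{u\in W^{1,p}(M,N):E_p(u)<b\}$ that agree on $Z_0$. Assume that $\Gamma$ is closed under homotopies in $\{E_p<b\}$ relative to $Z_0$. If*
$$c=\inf_{F\in\Gamma}\max_{z\in Z}E_p(F(z))$$
*exceeds $E_p(F(z))$ for all $z\in Z_0$, then $c$ is the energy of a stationary $p$-harmonic map.*

**Corollary E.** *Let $M$ be closed, $p\notin\{2,\dots,n\}$ and $0<a<b\le\infty$. If no stationary $p$-harmonic map has energy in $[a,b)$, then the inclusion $\{E_p<a\}\subset\{E_p<b\}$ is a weak homotopy equivalence.*

The closest earlier result is due to Stern [St], who studied the mountain pass energy $\gamma_p(u,v)$ of paths joining two maps in $W^{1,p}(M,N)$. For non-integer $p$ he used the relaxation of [W1] to find stationary maps with energy between a smaller quantity $\gamma_p^*(u,v)$ and $\gamma_p(u,v)$. By Theorem D, $\gamma_p(u,v)$ itself is a critical value whenever it is finite and exceeds $E_p(u)$ and $E_p(v)$.

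We do not discuss boundary values or the regularity of the critical points. For $p<n$, we make no claim about weak limits of weakly $p$-harmonic maps that fail the condition on $\sigma$.

The reason for Theorem B is algebraic. The stress tensor in (1.2), and every average of it, has rank at least $n-\lfloor p\rfloor$. We show that an almost divergence free tensor of this rank cannot put much mass on sets of smaller dimension. On the other hand, energy can be lost only in dimension at most $n-p$, which is smaller when $p$ is not an integer.

For Theorem C we replace the Coulomb frames of [FMS] and [W2] by parallel transport along the mollifications of the map. This is modeled on Tao's caloric gauge [T].

In §2 we prove the dimension estimate. Theorem B is proved in §3, Theorem C in §4, and Theorem D and Corollary E in §5.

Throughout, $a(\xi)=|\xi|^{p-2}\xi$, $\mu_k=|du_k|^p\,dv_g$ and $\Lambda=\sup_kE_p(u_k)$. The letter $C$ denotes constants independent of $k$.

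## §2 A dimension estimate for almost divergence free tensors

A matrix-valued measure whose divergence is a measure, and whose polar has rank at least $\ell$, vanishes on $\mathcal H^\ell$-null sets. This is a theorem of Arroyo-Rabasa, De Philippis, Hirsch and Rindler [ADHR]; see also [A], and [ASW] for martingale models. It says nothing about absolutely continuous measures such as $\mu_k$. We need a quantitative version that holds at all scales and tolerates errors.

Let $1\le\ell\le n$, and let $\mathcal K$ be a compact convex set of $n\times n$ matrices, all of rank at least $\ell$. Let $U\subset\mathbf R^n$ be open, $\mu$ a finite absolutely continuous measure on $U$, and $S:U\to\mathcal K$ a Borel map. For an open cube $Q\subset U$ put
$$\delta(Q)=\sup\Big\{\int\operatorname{tr}(S\,DX)\,d\mu:\ X\in C^1_c(Q,\mathbf R^n),\ |DX|\le1\Big\}.$$

**Proposition 2.1.** *For $0<s<\ell$ there is $C=C(n,\mathcal K,s)$ with the following property. Let $K\subset U$ be compact and $0<\sqrt n\,\rho<\operatorname{dist}(K,\partial U)$. Suppose that $\sum_i\delta(Q_i)\le\delta_0$ for every finite family of disjoint cubes $Q_i\subset U$ of side at most $\rho$. Then for every integer $J\ge1$ there is a Borel set $G\subset K$ such that*
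$$\mu(K\setminus G)\le C\big(J^{-1}\mu(U)+\delta_0\big), \tag{2.1}$$
$$\mu(B_r(x))\le C^J(r/\rho)^s\mu(U)\qquad\text{for }x\in G,\ 0<r\le\rho. \tag{2.2}$$

**Proof.** For each $t\in\{0,\frac13\}^n$ consider the dyadic grid whose cubes of level $j\ge0$ are
$$\rho\big(t+2^{-j}(z+(0,1)^n)\big),\qquad z\in\mathbf Z^n .$$
We use only the cubes of level $0$ that meet $K$ and their descendants. All of these lie in $U$. The sets $2^{-j}\mathbf Z$ and $\frac13+2^{-j}\mathbf Z$ are at distance $2^{-j}/3$. Hence, for $x\in K$ and $r=2^{-j}\rho$, one of the grids has a cube of side $r$ containing $B_{r/6}(x)$.

Let $S_Q\in\mathcal K$ be the $\mu$-average of $S$ over $Q$, chosen arbitrarily in $\mathcal K$ if $\mu(Q)=0$. For an integer $q$ to be fixed, put
$$v(Q)=\sum_{Q'}\mu(Q')\,|S_{Q'}-S_Q|^2,$$
where $Q'$ runs over the descendants of $Q$ that are $q$ levels below it. Call $Q$ *good* if
$$v(Q)\le4^{-q}\mu(Q)\qquad\text{and}\qquad\delta(Q)\le2^{-q}\mu(Q). \tag{2.3}$$

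*Step 1: decay in a good cube.* Let $Q$ be a good cube of side $r$ containing $B_{r/6}(x)$, and let $0<\lambda\le\frac1{48}$. We claim that
$$\mu(B_{\lambda r}(x))\le C_0\big(\lambda^\ell+\lambda^{-2}2^{-q}\big)\mu(Q),\qquad C_0=C_0(n,\mathcal K). \tag{2.4}$$
By scaling we may take $r=1$. Let $X\in C^2_c(Q,\mathbf R^n)$. On each $Q'$, replace $DX$ by its value at the center. This gives
$$\Big|\int\operatorname{tr}\big((S-S_Q)DX\big)d\mu\Big|\le C\|X\|_{C^2}\Big(\sum_{Q'}\mu(Q')|S_{Q'}-S_Q|+2^{-q}\mu(Q)\Big).$$
By the Cauchy–Schwarz inequality and (2.3),
$$\Big|\int\operatorname{tr}(S_Q\,DX)\,d\mu\Big|\le C2^{-q}\|X\|_{C^2}\,\mu(Q). \tag{2.5}$$

The $\ell$-th singular value is bounded below on $\mathcal K$. So there is an $\ell$-dimensional subspace $W$ such that each $w\in W$ can be written as $w=S_Qe$ with $|e|\le C|w|$. Choose a smooth $\phi$ with $1_{B_\lambda(x)}\le\phi\le1_{B_{2\lambda}(x)}$ and $\|\phi\|_{C^2}\le C\lambda^{-2}$.

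For $w\in W$ with $|w|\le\frac1{12}$ and $0\le t\le1$, the field $X=\phi(\cdot-tw)e$ is compactly supported in $Q$, and
$$\operatorname{tr}(S_QDX)=w\cdot\nabla\phi(\cdot-tw).$$
Integrating (2.5) in $t$, we get
$$\int\phi\,d\mu\le\int_Q\phi(y-w)\,d\mu(y)+C\lambda^{-2}2^{-q}\mu(Q).$$
For each $y$, the average of $\phi(y-w)$ over $w\in W\cap B_{1/12}$ is at most $C\lambda^\ell$. Averaging in $w$ proves (2.4).

Now choose $m$ so large that $\lambda=\sqrt n\,2^{-m}$ satisfies $\lambda\le\frac1{48}$ and $C_0\lambda^\ell\le\frac122^{-ms}$. Then fix $q$ with $C_0\lambda^{-2}2^{-q}\le\frac122^{-ms}$. For $x\in K$ put
$$r_j=2^{-mj}\rho,\qquad b_j(x)=\mu(B_{\sqrt n\,r_j}(x)).$$
We always have $b_{j+1}(x)\le b_j(x)$. By (2.4),
$$b_{j+1}(x)\le2^{-ms}b_j(x)\quad\text{if all cubes of side $r_j$ containing $x$ are good.} \tag{2.6}$$

*Step 2: most points lie in few bad cubes.* Fix a grid, and let $S_j$ equal $S_Q$ on each cube $Q$ of level $j$. This is a bounded martingale with respect to $\mu$, so
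$$\sum_{Q\text{ of level }j}v(Q)=\|S_{j+q}\|_{L^2(\mu)}^2-\|S_j\|_{L^2(\mu)}^2 .$$
Summing over $j$ gives $\sum_Qv(Q)\le Cq\,\mu(U)$. Let $\nu(x)$ be the number of cubes, in all grids, that contain $x$ and violate the first condition in (2.3). Then
$$\int\nu\,d\mu\le4^q\sum_Qv(Q)\le C\mu(U).$$

Let $Y$ be the union of the cubes that violate the second condition in (2.3). In each grid the maximal such cubes are disjoint, so $\mu(Y)\le2^{n+q}\delta_0$. Therefore
$$G=\{x\in K\setminus Y:\ \nu(x)\le J\}$$
satisfies (2.1).

For $x\in G$, the condition in (2.6) fails for at most $J$ values of $j$. Hence $b_j(x)\le2^{-ms(j-J)}\mu(U)$. Choosing $j$ with $r_{j+1}<r\le r_j$ gives (2.2). ∎

## §3 Proof of Theorem B

Since $P(u)\,du=du$, formula (1.1) implies
$$\Big|\tau(u)[\varphi]-\int_M\langle a(du),d\varphi\rangle\Big|\le C\int_M|\varphi|\,|du|^p. \tag{3.1}$$
In a coordinate ball $U\subset\mathbf R^n$, let $u^r=\eta_r*u$ be the mollification of $u$ by a standard kernel supported in $B_r$. If $B_r(x)\Subset U$, then
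$$|du^r(x)|+|\partial_ru^r(x)|\le Cr^{-n}\int_{B_r(x)}|du|\le\frac Cr\Big(r^{p-n}\int_{B_r(x)}|du|^p\Big)^{1/p}. \tag{3.2}$$
The left side is also at most $C/r$, because $u$ is bounded.

The main step is to show that $u_k$ is close to its mollification on most of its own energy measure.

**Lemma 3.1.** *Let $p\notin\{2,\dots,n\}$, $\Lambda<\infty$ and $\|\sigma(u_k)\|\to0$. Every point of $M$ lies in a coordinate ball $U$ such that, for all compact $K\subset U$,*
$$\lim_{r\to0}\ \limsup_{k\to\infty}\int_K|u_k-u_k^r|\,d\mu_k=0. \tag{3.3}$$

**Proof.** If $p>n$, integrating (3.2) in $r$ gives $|u_k-u_k^r|\le Cr^{1-n/p}$, and (3.3) follows.

Now let $p<n$ be a non-integer. Put $\ell=n-\lfloor p\rfloor$ and fix $s$ with
$$n-p<s<\ell .$$
Consider the compact convex set
$$\mathcal K_0=\{I-pH:\ H=H^T\ge0,\ \operatorname{tr}H=1\}.$$
Such a matrix $H$ has the eigenvalue $1/p$ with multiplicity at most $\lfloor p\rfloor$. Hence all elements of $\mathcal K_0$ have rank at least $\ell$. The same holds in a small closed convex neighborhood $\mathcal K$ of $\mathcal K_0$.

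Take normal coordinates on a small ball $U$, and define
$$S_k=I-pH_k,\qquad (H_k)^j_i=|du_k|^{-2}g^{jl}\langle\partial_lu_k,\partial_iu_k\rangle,$$
with $H_k=I/n$ where $du_k=0$. If $U$ is small enough, then $g$ is close to the identity, and $S_k$ takes values in $\mathcal K$ for every $k$. By (1.2),
$$\Big|\sigma(u_k)[X]-\int\operatorname{tr}(S_kDX)\,d\mu_k\Big|\le C\int|X|\,d\mu_k\qquad\text{for }X\in C^1_c(U,\mathbf R^n).$$

Suppose that $X_i$ are supported in disjoint cubes of side at most $\rho\le1$, with $|DX_i|\le1$. Then $X=\sum X_i$ satisfies $|DX|\le1$ and $|X|\le C\rho$. So, for small $\rho$, Proposition 2.1 applies to $\mu_k$ and $S_k$ with
$$\delta_0=C(\|\sigma(u_k)\|+\rho\Lambda).$$

Let $G_k$ be the set it provides. By (2.2) and (3.2), for almost every $x\in G_k$ and all $r\le\rho$,
$$|u_k(x)-u_k^r(x)|\le\int_0^r|\partial_tu_k^t(x)|\,dt\le C(J,\rho)\,r^{(s+p-n)/p}.$$
The exponent is positive. On $K\setminus G_k$ we use (2.1) and the boundedness of $u_k$. Together these give
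$$\limsup_{r\to0}\ \limsup_{k\to\infty}\int_K|u_k-u_k^r|\,d\mu_k\le C\Lambda\,(J^{-1}+\rho),$$
with $C$ independent of $J$ and $\rho$. Let $J\to\infty$ and $\rho\to0$. ∎

**Proof of Theorem B(a).** Pass to a subsequence such that $u_k\to u$ weakly in $W^{1,p}_{\rm loc}$, strongly in $L^p_{\rm loc}$ and almost everywhere. Let $U$ be as in Lemma 3.1, and let $0\le\phi\in C_c^\infty(U)$ have support $K$.

For small $r$, the test maps $\varphi_k=\phi\,(u_k-u_k^r)$ satisfy $\|\varphi_k\|\le C$. Also $\|u_k-u_k^r\|_{L^p(K)}\le Cr$. Hence (3.1) yields
$$\int\phi\,\langle a(du_k),du_k-du_k^r\rangle\le C\|\tau(u_k)\|+C\int_K|u_k-u_k^r|\,d\mu_k+Cr .$$
By convexity, the left side is at least $\frac1p\int\phi\,(|du_k|^p-|du_k^r|^p)$.

For fixed $r$ we have $du_k^r\to du^r$ uniformly on $K$. Moreover $du^r\to du$ in $L^p(K)$ as $r\to0$. Letting $k\to\infty$ and then $r\to0$, and using (3.3), we obtain
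$$\limsup_{k\to\infty}\int\phi\,|du_k|^p\le\int\phi\,|du|^p .$$
By the uniform convexity of $L^p$, $du_k\to du$ strongly in $L^p_{\rm loc}$. For fixed $\varphi$ and $X$, the integrals (1.1) and (1.2) are continuous under this convergence. Thus $\tau(u)=0$ and $\sigma(u)=0$. ∎

**Proof of Theorem B(b).** We use long geodesic necks, as in Parker's example on surfaces [Pa]. Assume that $0\in M$, and write $x=(z,y)\in\mathbf R^p\times\mathbf R^{n-p}$. Let $\gamma:\mathbf R\to N$ be a unit speed geodesic, let $\rho_0=\frac14$, and put
$$u_k=\gamma(\theta_k),\qquad\theta_k(x)=k^{-1/p}\min\{k,\log^+(\rho_0/|z|)\}.$$
Then $|du_k|^p=k^{-1}|z|^{-p}$ in the region $D_k=\{\rho_0e^{-k}<|z|<\rho_0\}$, and $du_k=0$ elsewhere. The energies are bounded and $u_k\to\gamma(0)$ almost everywhere. However, $\mu_k$ converges to a positive multiple of $\mathcal H^{n-p}$ on $\{z=0\}$. So no subsequence converges strongly.

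Since $\gamma''$ is normal to $N$,
$$\tau(u_k)[\varphi]=\int\big\langle a(d\theta_k),d\langle\varphi,\gamma'(\theta_k)\rangle\big\rangle .$$
The function $\theta_k$ is $p$-harmonic in $D_k$. Its flux through each of the two boundary cylinders is $O(k^{-(p-1)/p})$. Integration by parts gives $\|\tau(u_k)\|\le Ck^{-(p-1)/p}$.

In $D_k$ the stress tensor is $k^{-1}|z|^{-p}(I-p\,\hat z\otimes\hat z)$, where $\hat z=(z/|z|,0)$. It is divergence free. Hence $\sigma(u_k)[X]$ is the sum of two boundary terms
$$\pm\frac{p-1}{k\rho^p}\int_{|z|=\rho}X\cdot\hat z=\pm\frac{p-1}{k\rho^p}\int_{|z|<\rho}\operatorname{div}_zX,\qquad\rho\in\{\rho_0e^{-k},\rho_0\}.$$
Thus $\|\sigma(u_k)\|\le C/k$. ∎

**Remark.** The condition on $\sigma$ cannot be dropped from Theorem B(a) for any $p<n$. In a Euclidean ball, take instead for $\theta_k$ the $p$-capacitary potential of a concentric ball of radius $1/k$, normalized to have energy $1$. The capacities tend to zero, and therefore so do the fluxes. Then $\|\tau(\gamma(\theta_k))\|\to0$, while $\gamma(\theta_k)$ converges weakly, but not strongly, to a constant.

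## §4 Proof of Theorem C

By Theorem B we may assume that $p\le n$. Throughout this section, $u_k\to u$ weakly in $W^{1,p}_{\rm loc}$, $\Lambda<\infty$ and $\|\tau(u_k)\|\to0$. If $p<n$, we also assume that $\|\sigma(u_k)\|\to0$.

The first lemma is essentially known [BM], [HLM]. We give the proof because our norm on $\tau$ is weaker than the usual one.

**Lemma 4.1.** *$a(du_k)\to a(du)$ weakly in $L^{p/(p-1)}_{\rm loc}$.*

**Proof.** Let $w_k=u_k-u$, $0\le\phi\in C_c^\infty(M)$ and $\delta>0$. Put $T(z)=z\min\{1,\delta/|z|\}$. Testing with $\phi\,T(w_k)$ and using (3.1), we find
$$\limsup_k\int\phi\,\langle a(du_k),d(T(w_k))\rangle\le C\delta .$$

Since $0\le DT\le I$, the integrand on $\{|w_k|>\delta\}$ is at least $-\phi|du_k|^{p-1}|du|$. The measure of $\{|w_k|>\delta\}\cap\operatorname{spt}\phi$ tends to zero, so the integral of this lower bound over that set tends to zero. By weak convergence, $\int_{\{|w_k|\le\delta\}}\phi\,\langle a(du),dw_k\rangle\to0$ as well. Hence
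$$\limsup_k\int_{\{|w_k|\le\delta\}}\phi\,\langle a(du_k)-a(du),du_k-du\rangle\le C\delta .$$

The integrand is nonnegative and $\delta$ is arbitrary. So $\langle a(du_k)-a(du),du_k-du\rangle\to0$ locally in measure. By strict monotonicity, $du_k\to du$ locally in measure. Since $a(du_k)$ is bounded in $L^{p/(p-1)}$, the lemma follows. ∎

Next we show that the points where the scaled energy is not small form a set of small $p$-capacity. This is the only place in this section where $\sigma$ is used. In Lemma 4.2 and its proof, balls are geodesic balls.

**Lemma 4.2.** *Let $K\subset M$ be compact and $\epsilon,\kappa>0$. There is $\rho_0>0$ such that, for all large $k$, some $\chi_k\in W^{1,p}(M,[0,1])$ with $\|\chi_k\|_{W^{1,p}}\le\kappa$ equals $1$ on*
$$A_k=\{x\in K:\ \mu_k(B_r(x))>\epsilon^pr^{n-p}\text{ for some }r\le\rho_0\}.$$

**Proof.** Let $r_0\le1$ be small compared with the injectivity radius near $K$. Consider any family of balls centered in $K$ with radii at most $r_0$. By Vitali's lemma it has a disjoint subfamily $\{B_i\}$, with radii $r_i$, such that the balls $5B_i$ cover its union. Take the supremum of the standard cut-off functions between $5B_i$ and $10B_i$. The result is a function $0\le\chi\le1$ that equals $1$ on the union, vanishes outside $\bigcup10B_i$, and satisfies
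$$\int\chi^p\le C\sum r_i^n,\qquad\int|d\chi|^p\le C\sum r_i^{n-p}. \tag{4.1}$$

Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[\frac34,\infty)$. For $x\in K$ let $f$ be the distance from $x$, and put
$$\Theta(x,r)=r^{p-n}\int\psi(f/r)\,d\mu_k .$$
Insert $X=\psi(f/r)f\nabla f$ in (1.2). Since $\nabla(f\nabla f)=I+O(f^2)$, we obtain
$$r^{n-p+1}\partial_r\Theta=-\sigma(u_k)[X]-p\int\frac fr\,\psi'(f/r)\,|du_k|^{p-2}|du_k(\nabla f)|^2+O(r^2)\mu_k(B_r(x)).$$
As $\psi'\le0$ and $\|X\|\le C$, it follows that
$$r\,\partial_r\Theta(x,r)\ge-C_1r^{p-n}\lambda_k(B_r(x))\qquad(r\le r_0), \tag{4.2}$$
where
$$\lambda_k(B)=\sup\{\sigma(u_k)[X]:\operatorname{spt}X\subset B,\ \|X\|\le1\}+r_0\,\mu_k(B).$$
For disjoint balls, $\sum\lambda_k(B_i)\le\|\sigma(u_k)\|+r_0\Lambda$. If $p=n$, then $\Theta$ is nondecreasing in $r$, and we take $\lambda_k=0$ instead.

Fix an integer $J$ and set
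$$\rho_0=\tfrac1210^{-J}r_0,\qquad\epsilon_1=2^{p-n-1}\epsilon^p,\qquad\epsilon_2=\frac{\epsilon_1}{C_1J\log10}.$$
Let $A'$ be the set of $x\in K$ with $\lambda_k(B_r(x))>\epsilon_2r^{n-p}$ for some $r\le r_0$. By (4.1), there is a function $\chi'$ equal to $1$ on $A'$ with
$$\|\chi'\|_{W^{1,p}}^p\le C\epsilon_2^{-1}(\|\sigma(u_k)\|+r_0\Lambda). \tag{4.3}$$
If $p=n$, then $A'$ is empty and we take $\chi'=0$.

For $x\in A_k\setminus A'$, choose a radius $r_x\le\rho_0$ as in the definition of $A_k$. Then $\Theta(x,2r_x)\ge2\epsilon_1$. Integrating (4.2) gives
$$\mu_k(B_r(x))\ge\epsilon_1r^{n-p}\qquad\text{for }2r_x\le r\le2\cdot10^Jr_x .$$
Let $O_j$ be the union of the balls $B_{2\cdot10^jr_x}(x)$ over these points $x$. For $0\le j<J$, (4.1) provides a function $\zeta_j$ equal to $1$ on $O_j$ and to $0$ outside $O_{j+1}$, with
$$\int\zeta_j^p\le Cr_0^p\Lambda/\epsilon_1,\qquad\int|d\zeta_j|^p\le C\Lambda/\epsilon_1 .$$

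The differential $d\zeta_j$ vanishes almost everywhere outside $O_{j+1}\setminus O_j$, and these sets are disjoint. So $\chi''=J^{-1}\sum_{j<J}\zeta_j$ equals $1$ on $A_k\setminus A'$ and satisfies
$$\|\chi''\|_{W^{1,p}}^p\le C\epsilon_1^{-1}\Lambda\,(r_0^p+J^{1-p}). \tag{4.4}$$
Put $\chi_k=\max\{\chi',\chi''\}$. In (4.3) and (4.4), choose first $J$ large, then $r_0$ small, and then $k$ large. ∎

We now write the equation with an antisymmetric potential, as in Rivière [R]. Extend $P$ to a smooth, compactly supported map from $\mathbf R^L$ to the symmetric matrices. Then
$$\omega=dP\,P-P\,dP$$
is a one-form on $\mathbf R^L$ with values in the antisymmetric matrices. For a map $v$ into $\mathbf R^L$, put $\nabla^v\varphi=d\varphi-(v^*\omega)\varphi$.

If $v$ takes values in $N$, then $P(v)^2=P(v)$, and so $P(v)\,d(P(v))\,P(v)=0$. It follows that $P(v)\nabla^v\varphi=P(v)\,d(P(v)\varphi)$. Therefore
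$$\tau(v)[\varphi]=\int_M\langle a(dv),\nabla^v\varphi\rangle . \tag{4.5}$$

The next lemma rotates a test map so that its covariant derivative hardly sees the small scales of $v$. From here on, balls are Euclidean balls in a chart.

**Lemma 4.3.** *Let $U$ be a coordinate ball, let $\varphi\in C_c^\infty(U,\mathbf R^L)$ have support $K$, and let $0<\rho<\operatorname{dist}(K,\partial U)$. For $v\in W^{1,p}(M,N)$ with $E_p(v)\le\Lambda$, there are a measurable $R:K\to SO(L)$ and a function $h$ with $\|h\|_{L^p(K)}\le C$ such that:*

*(i) $V=R\varphi$, extended by zero, belongs to $W^{1,p}$, and $\|V\|\le C$;*

*(ii) $|R-I|\le C\rho h$;*

*(iii) for each $\beta>0$, at almost every $x\in K$ such that $r^{p-n}\int_{B_r(x)}|dv|^p\le\beta^p$ for all $r\le\rho$,*
$$|\nabla^vV-R\,\nabla^{v^\rho}\varphi|\le C\beta h .$$

*The constant $C$ does not depend on $v$, $\rho$ or $\beta$.*

**Proof.** Put $h(x)=\sup_{r\le\rho}r^{-n}\int_{B_r(x)}|dv|$. The maximal theorem gives $\|h\|_{L^p(K)}\le C$. For $x$ near $K$ and $0<r\le\rho$, solve
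$$\partial_rR_r=\omega(v^r)(\partial_rv^r)\,R_r,\qquad R_\rho=I .$$
The solution is smooth in $(x,r)$ and takes values in $SO(L)$. Put $V_r=R_r\varphi$.

Pull back the connection $d-\omega$ by the smooth map $(x,r)\mapsto v^r(x)$, and denote its components by $\mathcal D_r$ and $\mathcal D_i$. The curvature of $d-\omega$ is bounded and $\mathcal D_rV_r=0$. Hence
$$|\partial_r(R_r^{-1}\mathcal D_iV_r)|=|\mathcal D_r\mathcal D_iV_r|=|[\mathcal D_r,\mathcal D_i]V_r|\le C|\partial_rv^r|\,|\partial_iv^r| .$$
Integrating from $r$ to $\rho$ gives
$$|\nabla^{v^r}V_r-R_r\nabla^{v^\rho}\varphi|\le C\int_r^\rho|\partial_tv^t|\,|dv^t|\,dt .$$

At a point as in (iii), (3.2) bounds each factor in the integral by $C\min\{h,\beta/t\}$. Since
$$\int_0^\infty\min\{h,\beta/t\}^2\,dt=2\beta h,$$
we obtain
$$|\nabla^{v^r}V_r-R_r\nabla^{v^\rho}\varphi|\le C\beta h . \tag{4.6}$$
At an arbitrary point of $K$, the same estimate holds with $\beta=1$, because $v$ is bounded. In particular $|dV_r|\le C(1+h)$ on $K$, for all $r$.

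Since $|\partial_rR_r|\le Ch$, the limit $R=\lim_{r\to0}R_r$ exists almost everywhere and satisfies (ii). Then $V_r\to V$ boundedly almost everywhere and weakly in $W^{1,p}$, which proves (i).

Finally, $v^r\to v$ in $W^{1,p}$ near $K$. So $\nabla^{v^r}V_r\to\nabla^vV$ weakly in $L^p$. The pointwise bound (4.6) is preserved under weak convergence, and this proves (iii). ∎

**Proof of Theorem C.** By a partition of unity and approximation, it suffices to show that $\tau(u)[\varphi]=0$ for $\varphi\in C_c^\infty(U,\mathbf R^L)$. Here $U$ is a coordinate ball so small that Euclidean and geodesic distances agree up to a factor $2$.

Let $K=\operatorname{spt}\varphi$ and $0<\epsilon,\kappa\le1$. Take $\rho_0$ and $\chi_k$ from Lemma 4.2. Fix
$$0<\rho<\min\{\kappa,\ \rho_0/2,\ \operatorname{dist}(K,\partial U)\}.$$
Apply Lemma 4.3 to $v=u_k$, obtaining $R_k$ and $V_k$, and put
$$\varphi_k=(1-\chi_k)V_k .$$
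Then $\|\varphi_k\|\le C$, so $\tau(u_k)[\varphi_k]\to0$.

At points of $K$ where $\chi_k\ne1$, the hypothesis of Lemma 4.3(iii) holds with $\beta=C\epsilon$. Since $\|d\chi_k\|_{L^p}\le\kappa$, it follows that
$$\big\|\nabla^{u_k}\varphi_k-(1-\chi_k)R_k\nabla^{u_k^\rho}\varphi\big\|_{L^p}\le C(\epsilon+\kappa).$$

As $k\to\infty$, $\nabla^{u_k^\rho}\varphi\to\nabla^{u^\rho}\varphi$ uniformly. As $\rho\to0$, $\nabla^{u^\rho}\varphi\to\nabla^u\varphi$ in $L^p$. The matrices $(1-\chi_k)R_k-I$ are uniformly bounded, and by Lemma 4.3(ii) their $L^p(K)$ norms are at most $C\kappa$. By the absolute continuity of the integral of $|\nabla^u\varphi|^p$, we conclude that
$$\limsup_{k\to\infty}\|\nabla^{u_k}\varphi_k-\nabla^u\varphi\|_{L^p}\le C\epsilon+o(1),$$
where $o(1)\to0$ as $\kappa\to0$.

Lemma 4.1 and (4.5) now give
$$|\tau(u)[\varphi]|=\lim_{k\to\infty}\Big|\int\langle a(du_k),\nabla^u\varphi-\nabla^{u_k}\varphi_k\rangle\Big|\le C\epsilon+o(1).$$
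Let $\kappa\to0$ and then $\epsilon\to0$. ∎

## §5 Proof of Theorem D and Corollary E

In this section $M$ is closed. For $\|\varphi\|\le1$, $\|X\|\le1$ and small $t>0$, define
$$\mathcal T_t(u;\varphi,X)=\Pi(u+t\varphi)\circ\Psi_t^{-1},\qquad\Psi_t(x)=\exp_x(tX(x)).$$

**Lemma 5.1.** *For every $p>1$ and $\Lambda<\infty$,*
$$E_p(\mathcal T_t(u;\varphi,X))=E_p(u)+t\big(p\,\tau(u)[\varphi]+\sigma(u)[X]\big)+o(t)$$
*as $t\to0$, uniformly for $E_p(u)\le\Lambda$, $\|\varphi\|\le1$ and $\|X\|\le1$.*

**Proof.** Put $u_t=\Pi(u+t\varphi)$. Taylor expansion of $D\Pi$ gives
$$|du_t-du-t\,d(P(u)\varphi)|\le Ct^2(|du|+|d\varphi|).$$
The derivative of $\xi\mapsto\int|\xi|^p$ is uniformly continuous on bounded subsets of $L^p$. Hence
$$E_p(u_t)=E_p(u)+pt\,\tau(u)[\varphi]+o(t)$$
uniformly. Also $\|du_t-du\|_{L^p}\le Ct$, so $|\sigma(u_t)[X]-\sigma(u)[X]|\le Ct$.

Identify tangent spaces by parallel transport along $t\mapsto\Psi_t(x)$. The Jacobi equation then gives $d\Psi_t=I+t\nabla X+O(t^2)$, uniformly in $X$. For small $t$, $\Psi_t$ is thus joined to the identity through local diffeomorphisms of the closed manifold $M$, so it is a diffeomorphism. Changing variables,
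$$E_p(u_t\circ\Psi_t^{-1})=\int_M|du_t\circ(d\Psi_t)^{-1}|^p\,|\det d\Psi_t|=E_p(u_t)+t\,\sigma(u_t)[X]+O(t^2).$$
Combining these expansions proves the lemma. ∎

**Proof of Theorem D.** By Theorem B(a), it suffices to find a Palais–Smale sequence with $E_p(u_k)\to c$. Suppose that there is none. Then there is $\epsilon>0$ such that
$$p\|\tau(u)\|+\|\sigma(u)\|>\epsilon\qquad\text{whenever }|E_p(u)-c|\le\epsilon. \tag{5.1}$$
We may decrease $\epsilon$ so that $c+\epsilon<b$, and so that $E_p\circ F<c-\epsilon$ on $Z_0$.

Apply Lemma 5.1 with $\Lambda=c+\epsilon$. Choose $0<t_0\le1$ such that the error term is at most $\epsilon t/2$ for $t\le t_0$. Then choose $F\in\Gamma$ with
$$\max_ZE_p\circ F\le c+\epsilon t_0/4 .$$

The set $Z_1=\{E_p\circ F\ge c-\epsilon\}$ is compact and disjoint from $Z_0$. For fixed $\varphi$ and $X$, the quantities $\tau(u)[\varphi]$ and $\sigma(u)[X]$ are continuous in $u\in W^{1,p}(M,N)$. By (5.1), we can therefore cover $Z_1$ by finitely many open sets $O_i\subset Z\setminus Z_0$, and find $\varphi_i$ and $X_i$ of norm at most $1$, such that
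$$p\,\tau(F(z))[\varphi_i]+\sigma(F(z))[X_i]<-\epsilon\qquad\text{for }z\in O_i .$$
Take continuous functions $\alpha_i\ge0$ supported in $O_i$, with $\sum\alpha_i\le1$ on $Z$ and $\sum\alpha_i=1$ on $Z_1$. Define
$$F_t(z)=\mathcal T_t\Big(F(z);\sum_i\alpha_i(z)\varphi_i,\sum_i\alpha_i(z)X_i\Big),\qquad0\le t\le t_0 .$$

The composition of a $W^{1,p}$ map with a $C^1$ diffeomorphism is jointly continuous in its two arguments. So $F_t$ is a homotopy of $F$ relative to $Z_0$. By Lemma 5.1,
$$E_p(F_t(z))\le E_p(F(z))-\epsilon t\sum_i\alpha_i(z)+\epsilon t/2 .$$
In particular the homotopy stays in $\{E_p<b\}$, and $F_{t_0}\in\Gamma$.

On $Z_1$ we have $E_p\circ F_{t_0}\le c-\epsilon t_0/4$. Outside $Z_1$ we have $E_p\circ F_{t_0}\le c-\epsilon/2$. This contradicts the definition of $c$. ∎

**Proof of Corollary E.** Let $j\ge0$, and let $F$ map the closed ball $\overline B^j$ continuously into $\{E_p<b\}$ and its boundary into $\{E_p<a\}$. Let $\Gamma$ be the homotopy class of $F$ in $\{E_p<b\}$ relative to the boundary, and let $c<b$ be its minimax value.

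If $c\ge a$, Theorem D gives a stationary $p$-harmonic map with energy in $[a,b)$, contrary to the hypothesis. So $c<a$, and $F$ is homotopic relative to the boundary to a map into $\{E_p<a\}$. As this holds for all $j$ and $F$, the inclusion is a weak homotopy equivalence. ∎
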